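\documentclass[12pt]{article}

\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[english]{babel}
\usepackage{fullpage}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbf E}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\sW}{\mathcal W}
\newcommand{\sI}{\mathcal I}
\newcommand{\sE}{\mathcal E}
\newcommand{\sN}{\mathcal N}
\renewcommand{\phi}{\varphi}
\renewcommand{\emptyset}{\varnothing}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}

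\begin{document}

\title{L\'evy fields and median geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  A L\'evy field on a metric space is an infinitely divisible random
  field which runs as a L\'evy process along shortest paths. We
  determine the complete Riemannian manifolds that carry a L\'evy field
  with jumps or, equivalently, embed isometrically in $L^1$ or in a
  median space. They are the round spheres, the Euclidean and real
  hyperbolic spaces, and the simply connected surfaces without
  conjugate points. We then turn to median spaces in which balls have
  bounded convex hulls. A uniform lattice of a symmetric space of
  non-compact type acts properly and coboundedly on such a median space
  if and only if the symmetric space is a product of real hyperbolic
  spaces. An infinite hyperbolic K\"ahler group does so if and only if
  it is a cocompact Fuchsian group up to a finite kernel.
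\end{abstract}

\section{Introduction}
\label{sec:introduction}

Let $(Y,d)$ be a metric space. A point $z$ lies \emph{between} $x$ and
$y$ if
\begin{displaymath}
  d(x,z)+d(z,y)=d(x,y).
\end{displaymath}
A set is \emph{convex} if it contains all points between any two of its
points. The space is \emph{median} if any three points have a unique
point $\med(x,y,z)$ lying between each two of them. Trees and $L^1$
spaces are median, and every median space embeds isometrically in an
$L^1$ space, see \cite{CDH}.

By Crofton's formula, the Euclidean distance between two points is the
measure of the hyperplanes that separate them. This embeds $\R^n$ in
$L^1$. Chentsov \cite{Chentsov} obtained L\'evy's Brownian motion on
$\R^n$ by placing a white noise on the hyperplanes, and the same works
for spheres and real hyperbolic spaces, see \cite{Robertson,TKU}. Any
symmetric infinitely divisible noise can be used instead. The result is
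a \emph{L\'evy field}, that is, an infinitely divisible field whose
restriction to each minimal geodesic is a prescribed L\'evy process.

The question of which Riemannian manifolds carry such fields goes back,
in the Gaussian case, to L\'evy and to Morozova and Chentsov \cite{MC}.
The existence problem for stable fields was taken up by Istas
\cite{Istas}. A Gaussian field exists exactly when the distance is of
negative type; obstructions to this are found in
\cite{Kokkendorff,MC,Venet}. For fields with jumps, negative type is
necessary but does not decide the matter. The complex hyperbolic plane
is of negative type by \cite{FH}, while it has no isometric embedding
in $L^1$, see \cite{CD}.

We solve the existence problem for all L\'evy fields with jumps.
Theorem~\ref{thr:manifolds} states that a complete Riemannian manifold
of dimension at least two carries such a field if and only if it embeds
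isometrically in $L^1$. This happens precisely for round spheres,
Euclidean spaces, real hyperbolic spaces, and simply connected surfaces
without conjugate points. No compactness, homogeneity or curvature
assumption is made.

The method is taken from the work of Ilienko, Molchanov and Vison\`a
\cite{IMV} on random valuations. They note that independence of
increments is a restriction on almost every function charged by the
L\'evy measure. Such a function can take only two values, and is then
described by a convex set. We run this argument along geodesics and
find that the functions jump across totally geodesic hypersurfaces. The
curvature is constant because such hypersurfaces have to occur in all
directions. In $\R^n$ the representation by half-spaces is due to Mori
\cite{Mori}. Cheeger and Kleiner \cite{CK} used a parallel analysis of
cut measures for maps from the Heisenberg group to $L^1$.

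The second step in \cite{IMV} is to extract further structure from the
invariance of the L\'evy measure. This leads us to the version of the
problem for groups, where the distance is prescribed only up to
quasi-isometry. Chatterji and Dru\c{t}u \cite{CD} proved that uniform
lattices in products of real hyperbolic spaces act properly and
coboundedly on median spaces, and showed that their construction breaks
down for complex hyperbolic spaces. This does not exclude actions of
complex hyperbolic lattices on other median spaces. Indeed, these
lattices do act properly on median spaces, see \cite{CDH}. They do not
act properly and cocompactly on CAT(0) cube complexes, by the work of
Delzant and Gromov \cite{DG} and of Delzant and Py \cite{DP}. Actions
of irreducible lattices in products on median spaces of finite rank
were studied by Fioravanti \cite{Fioravanti}.

Theorem~\ref{thr:lattices} is the converse of the theorem of Chatterji
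and Dru\c{t}u for median spaces in which balls have bounded convex
hulls. This class contains all median spaces of finite rank, all proper
locally convex ones, and the spaces of infinite rank built in
\cite{CD}. Theorem~\ref{thr:kaehler} treats all hyperbolic K\"ahler
groups in the same setting. We have not been able to remove the
assumption on convex hulls from these two theorems.

Section~\ref{sec:basic} defines L\'evy fields and constructs a
measurable version of their L\'evy measure. The functions charged by
this measure are described in Section~\ref{sec:jump}, and the manifolds
are classified in Section~\ref{sec:manifolds}.
Section~\ref{sec:stationary} relates invariant L\'evy measures to
pluriharmonic functions. The results on groups are derived in
Section~\ref{sec:median}.

\section{Basic properties of L\'evy fields}
\label{sec:basic}

Fix a point $o\in Y$ and a symmetric L\'evy exponent
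\begin{displaymath}
  \psi(u)=\frac{\sigma^2u^2}{2}+\int(1-\cos ur)\,\theta(dr),
\end{displaymath}
where $\theta$ is a symmetric measure on $\R\setminus\{0\}$ with
$c_\theta=\int\min(1,r^2)\,\theta(dr)<\infty$. Symmetry is unavoidable,
since a geodesic can be traversed in both directions.

\begin{definition}
  A \emph{L\'evy field} with exponent $\psi$ is a real-valued random
  field $X$ on $Y$ with $X(o)=0$ and infinitely divisible
  finite-dimensional distributions, such that
  \begin{displaymath}
    \E e^{iu(X(x)-X(y))}=e^{-d(x,y)\psi(u)},\quad x,y\in Y,\ u\in\R,
  \end{displaymath}
  and $X(z)-X(x)$ is independent of $X(y)-X(z)$ whenever $z$ lies
  between $x$ and $y$. The field \emph{has jumps} if $\theta\neq0$.
\end{definition}

\begin{example}[Chentsov's construction]
  \label{ex:chentsov}
  Let $Y\subset L^1(\Omega)$, and let $S_x\subset\Omega\times\R$ be the
  region between the graphs of $x$ and $o$. Then $S_x\triangle S_y$ has
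  measure $d(x,y)$. If $z$ lies between $x$ and $y$, then
  $S_x\triangle S_z$ and $S_z\triangle S_y$ are disjoint up to a null
  set. Let $Z$ be the independently scattered noise on $\Omega\times\R$
  whose value on a set of measure $t$ has exponent $t\psi$. Then
  $X(x)=Z(S_x)$ is a L\'evy field with exponent $\psi$.
\end{example}

Until the end of Section~\ref{sec:manifolds}, $M$ is a smooth connected
complete Riemannian manifold of dimension $n\geq2$ without boundary,
and $d$ is its geodesic distance. Isometric embeddings are understood
as maps preserving $d$.

\begin{lemma}
  \label{lemma:levy}
  For a L\'evy field $X$ on $M$, there exist a $\sigma$-finite measure
  space $(S,\Lambda)$ and a jointly measurable function
  $(s,x)\mapsto g_s(x)$ with the following property. For all
  $x_1,\dots,x_k\in M$, the L\'evy measure of $(X(x_1),\dots,X(x_k))$
  is, outside the origin, the image of $\Lambda$ under
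  $s\mapsto(g_s(x_1),\dots,g_s(x_k))$.
\end{lemma}
\begin{proof}
  Let $D\subset M$ be countable and dense. The restriction of $X$ to
  $D$ has a unique L\'evy measure $\Lambda$ on $S=\R^D$ with no mass at
  the origin, see \cite[Theorem~2.8]{Rosinski}. It is $\sigma$-finite
  because $D$ is countable, and
  \begin{equation}
    \label{eq:chebyshev}
    \Lambda\{s:|s(x)-s(y)|>2^{-j}\}\leq 4^jc_\theta\, d(x,y),
    \quad x,y\in D,\ j\geq1.
  \end{equation}
  Choose Borel maps $\pi_j:M\to D$ with $d(x,\pi_jx)\leq8^{-j}$. Put
  $g_s(x)=\lim_j s(\pi_jx)$ if a finite limit exists, and $g_s(x)=0$
  otherwise.

  Let $\Lambda'$ be the L\'evy measure of $X$ restricted to
  $D\cup\{x_1,\dots,x_k\}$. It also satisfies \eqref{eq:chebyshev}, so
  the Borel--Cantelli lemma gives $s(x_i)=g_{s|_D}(x_i)$ for
  $\Lambda'$-almost all $s$. The projection of $\Lambda'$ to $\R^D$
  agrees with $\Lambda$ outside the origin, and $g_0=0$. The claim
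  follows.
\end{proof}

In particular, for Borel $B\subset\R\setminus\{0\}$,
\begin{equation}
  \label{eq:increment}
  \Lambda\{s:g_s(x)-g_s(y)\in B\}=d(x,y)\,\theta(B).
\end{equation}
The L\'evy measure of an infinitely divisible vector with independent
components is carried by the coordinate axes, see
\cite[Exercise~12.10]{Sato}. Hence, if $z$ lies between $x$ and $y$,
then
\begin{equation}
  \label{eq:axes}
  g_s(z)\in\{g_s(x),g_s(y)\}\quad\text{for $\Lambda$-almost all } s.
\end{equation}

\section{Functions with a single jump}
\label{sec:jump}

Almost every pair $(x,y)\in M^2$ is joined by a unique minimal geodesic
$c_{xy}:[0,1]\to M$. We say that a Borel function $g:M\to\R$ has a
\emph{single jump} if
\begin{equation}
  \label{eq:single}
  g(c_{xy}(t))\in\{g(x),g(y)\}
\end{equation}
for almost all $(x,y,t)\in M^2\times(0,1)$. Let $S_0$ be the set of
$s\in S$ such that $g_s$ has a single jump. By \eqref{eq:axes} and
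Fubini's theorem, $\Lambda(S\setminus S_0)=0$.

Call an open ball $U\subset M$ \emph{small} if any two of its points
are joined by exactly one geodesic inside $U$, and this geodesic is the
unique minimal one and depends smoothly on its end-points. Every point
has such a neighbourhood. For $q\in U$, the inverse $\log_q$ of the
exponential map sends $U$ diffeomorphically onto a star-shaped open
subset of $T_qM$. Closures and boundaries of subsets of $U$ are taken
relative to $U$.

An open set $A\subset U$ is a \emph{half-space} of $U$ if
$\partial A\neq\emptyset$ and, for every $q\in\partial A$, there is a
unit vector $\nu\in T_qM$ such that
\begin{equation}
  \label{eq:half-space}
  A=\{x\in U:\langle\log_qx,\nu\rangle>0\}.
\end{equation}
In this case $\partial A$ is a smooth hypersurface with normal $\nu$ at
$q$. It contains every geodesic of $U$ tangent to it, and so is totally
geodesic.

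\begin{lemma}
  \label{lemma:half-space}
  Let $U$ be a small ball, let $g$ have a single jump, and let
  $E\subset\R$ be Borel. If both $A=U\cap g^{-1}(E)$ and
  $B=U\setminus A$ have positive volume, then $A$ coincides with a
  half-space of $U$ up to a null set.
\end{lemma}
\begin{proof}
  The map $(x,y,t)\mapsto(x,z,t)$ with $z=c_{xy}(t)$ is a
  diffeomorphism of $U^2\times(0,1)$ onto an open set. On this set,
  \begin{displaymath}
    y=R_{z,t}x=\exp_z\Big(-\frac{1-t}{t}\log_zx\Big),
  \end{displaymath}
  and each $R_{z,t}$ is a diffeomorphism between open subsets of $U$.
  Let $A^\circ$ be the open set of points having a neighbourhood in
  which $A$ has full measure. Define $B^\circ$ in the same way.

  Let $x\neq y$ be density points of $A$, and let $z_0=c_{xy}(t_0)$
  with $0<t_0<1$. Diffeomorphisms preserve density points. Hence, for a
  sufficiently small ball $V$ around $x$, the volume of
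  $V\cap A\cap R_{z,t}^{-1}A$ is positive at $(z,t)=(z_0,t_0)$. This
  volume is continuous in $(z,t)$, as one sees by approximating $\1_A$
  in $L^1$ by continuous functions. So it is positive near $(z_0,t_0)$,
  and \eqref{eq:single} shows that almost every $z$ near $z_0$ belongs
  to $A$. Thus, $z_0\in A^\circ$.

  It follows that $A^\circ$ is non-empty and convex, and that almost
  all points of $A$ belong to $\cl A^\circ$. The same holds for $B$,
  whence
  \begin{equation}
    \label{eq:complement}
    B^\circ=U\setminus\cl A^\circ,\qquad A^\circ=U\setminus\cl B^\circ.
  \end{equation}
  Since $U$ is connected, $A^\circ$ and $B^\circ$ have a common
  non-empty boundary.

  If $x\in\cl A^\circ$, $y\in A^\circ$ and $0<t<1$, then
  $z=c_{xy}(t)\in A^\circ$. Indeed, for $x'\in A^\circ$ close to $x$,
  we have $R_{z,t}x'\in A^\circ$, and $z$ lies between these two
  points.

  Fix $q\in\partial A^\circ$. By the last observation and
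  \eqref{eq:complement}, if a geodesic ray from $q$ in $U$ meets
  $A^\circ$, then the opposite open ray lies in $B^\circ$. The same is
  true with $A^\circ$ and $B^\circ$ interchanged. Therefore,
  $A^\circ=\log_q^{-1}C$ and $B^\circ=\log_q^{-1}(-C)$ for an open cone
  $C\subset T_qM$, and $\cl C$ is the complement of $-C$.

  For $v,w\in C$ and small $\eps>0$, the midpoint $x_\eps$ of
  $\exp_q(\eps v)$ and $\exp_q(\eps w)$ belongs to $A^\circ$, and
  $\eps^{-1}\log_qx_\eps\to(v+w)/2$. Hence, $\cl C$ is a closed convex
  cone different from $T_qM$, and it is contained in some half-space
  $\{\langle\cdot,\nu\rangle\geq0\}$. Its complement $-C$ then contains
  $\{\langle\cdot,\nu\rangle<0\}$, so that
  $C=\{\langle\cdot,\nu\rangle>0\}$. Thus, $A^\circ$ is a half-space.
  Its boundary is a null set, and so $A=A^\circ$ almost everywhere.
\end{proof}

\begin{theorem}
  \label{thr:two-valued}
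  If $g$ has a single jump and $U$ is a small ball, then either $g$ is
  constant almost everywhere on $U$, or $g=a+r\1_A$ almost everywhere
  on $U$, where $a\in\R$, $r>0$ and $A$ is a half-space of $U$.
\end{theorem}
\begin{proof}
  By Lemma~\ref{lemma:half-space}, it suffices to show that the
  essential range of $g$ on $U$ has at most two points. Otherwise, the
  lemma provides disjoint half-spaces $A_1,A_2,A_3$ whose union has
  full measure in $U$. A point $q\in\partial A_1$ belongs to the
  boundary of another of them, say $A_2$. By \eqref{eq:half-space},
  $A_1$ and $A_2$ correspond to disjoint, and hence opposite, open
  half-spaces of $T_qM$. Then $A_3$ is a null set, a contradiction.
\end{proof}

In the second case of Theorem~\ref{thr:two-valued}, we call
$\partial A$ the \emph{wall} of $g$ in $U$.

\section{Manifolds carrying L\'evy fields with jumps}
\label{sec:manifolds}

The next result shows that walls occur near every point and in almost
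every prescribed direction, in the sense of approximation.

\begin{proposition}
  \label{prop:directions}
  Let $X$ be a L\'evy field with jumps, let $U$ be a small ball, and
  let $p\in U$. For every unit vector $\nu\in T_pM$, there exist
  $s_k\in S_0$ and points $q_k$ on the walls of $g_{s_k}$ in $U$, with
  unit normals $\nu_k$, such that $(q_k,\nu_k)\to(p,\nu)$.
\end{proposition}
\begin{proof}
  Let $\sN$ be the set of unit vectors at $p$ which arise as such
  limits. It is closed and symmetric. Choose $\delta>0$ with
  $c=\theta(\{|r|>\delta\})>0$. Let $\mu$ be the restriction of
  $c^{-1}\Lambda$ to those $s\in S_0$ for which $g_s=a_s+r_s\1_{A_s}$
  on $U$ with $r_s>\delta$. By \eqref{eq:increment} and Fubini's
  theorem, for every finite signed measure $\eta$ on $U$ with a
  density,
  \begin{equation}
    \label{eq:crofton}
    \iint d(x,y)\,\eta(dx)\eta(dy)
    =2\int\eta(A_s)\,\eta(U\setminus A_s)\,\mu(ds).
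  \end{equation}

  Let $\rho>0$ be small. If $\partial A_s$ meets the open ball
  $B(p,\rho)$, then \eqref{eq:half-space} shows that both $A_s$ and its
  complement fill at least a fixed proportion of $B(p,2\rho)$. Taking
  $\eta$ in \eqref{eq:crofton} to be the normalised volume on
  $B(p,2\rho)$, we obtain
  \begin{equation}
    \label{eq:hitting}
    \mu\{s:\partial A_s\cap B(p,\rho)\neq\emptyset\}\leq C\rho,
  \end{equation}
  where $C$ does not depend on $\rho$.

  For a function $\phi$ on $T_pM$ with zero integral, put
  \begin{displaymath}
    \sE(\phi)=-\iint|v-w|\,\phi(v)\phi(w)\,dv\,dw,\qquad
    J(\phi)=\sup_{\nu\in\sN,\ t\in\R}
    \Big|\int_{\langle v,\nu\rangle>t}\phi(v)\,dv\Big|,
  \end{displaymath}
  with $\sup\emptyset=0$. Assume that $\phi$ is bounded and vanishes
  outside $\{|v|<T\}$. Let $\eta_\eps$ be the image of $\phi(v)\,dv$
  under $v\mapsto\exp_p(\eps v)$. Then $\eta_\eps(A_s)=0$ unless
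  $\partial A_s$ meets $B(p,T\eps)$. By \eqref{eq:crofton} and
  \eqref{eq:hitting},
  \begin{equation}
    \label{eq:blow-up}
    -\frac1\eps\iint d(x,y)\,\eta_\eps(dx)\eta_\eps(dy)
    \leq 2CT\sup_s\eta_\eps(A_s)^2.
  \end{equation}
  The left-hand side tends to $\sE(\phi)$ as $\eps\downarrow0$.

  To bound the right-hand side, let $\eps_k\downarrow0$ and consider
  walls through $q_k=\exp_p(\eps_kv_k)$, $|v_k|<T$, with inner normals
  $\nu_k$. Along a subsequence, $v_k\to v_0$ and $\nu_k\to\nu\in\sN$.
  Then
  \begin{displaymath}
    \eps_k^{-1}\big\langle\log_{q_k}\exp_p(\eps_kv),\nu_k\big\rangle
    \to\langle v-v_0,\nu\rangle.
  \end{displaymath}
  By \eqref{eq:half-space} and dominated convergence,
  \eqref{eq:blow-up} yields
  \begin{equation}
    \label{eq:energy}
    \sE(\phi)\leq 2CT\,J(\phi)^2.
  \end{equation}

  Suppose that $\sN$ is not the whole unit sphere. Choose a real
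  Schwartz function $\phi_0\neq0$ whose Fourier transform vanishes near
  the origin and on all lines $\R\nu$, $\nu\in\sN$. Its marginals in
  these directions vanish, so $J(\phi_0)=0$. On the other hand,
  $\sE(\phi_0)$ is a positive multiple of
  $\int|\hat\phi_0(\xi)|^2|\xi|^{-n-1}d\xi>0$. Let $\phi_T$ be
  $\phi_0\1_{|v|<T}$, corrected by a multiple of $\1_{|v|<1}$ so as to
  have zero integral. As $T\to\infty$, we have
  $\sE(\phi_T)\to\sE(\phi_0)$ and
  $J(\phi_T)\leq\|\phi_T-\phi_0\|_1=O(T^{-1})$. This contradicts
  \eqref{eq:energy}.
\end{proof}

The walls also restrict the global behaviour of geodesics.

\begin{lemma}
  \label{lemma:two-geodesics}
  If $M$ carries a L\'evy field with jumps, then no two points of $M$
  are joined by exactly two minimal geodesics.
\end{lemma}
\begin{proof}
  Suppose that $p$ and $q$ are such points, and let $e_1\neq e_2$ be
  the initial unit vectors of the two geodesics at $p$. Choose a unit
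  vector $\nu$ close to the direction of $e_1-e_2$ but not parallel to
  it, and then a vector $w$, so that
  \begin{displaymath}
    \langle\nu,e_1\rangle>0>\langle\nu,e_2\rangle,\qquad
    \langle w,e_1-e_2\rangle>0>\langle w,\nu\rangle.
  \end{displaymath}
  Put $p_1=\exp_p(\eps w)$ and $p_2=\exp_p(-\eps w)$. The first
  variation formula gives
  \begin{displaymath}
    d(p_1,q)\leq d(p,q)-\eps\langle w,e_1\rangle+o(\eps).
  \end{displaymath}
  If the initial vectors of minimal geodesics from $p_1$ to $q$ tended
  to $e_2$ along some sequence $\eps\downarrow0$, it would also give
  $d(p,q)\leq d(p_1,q)+\eps\langle w,e_2\rangle+o(\eps)$, contrary to
  the choice of $w$. Hence, these initial vectors tend to $e_1$. Those
  of minimal geodesics from $p_2$ to $q$ tend to $e_2$ for the same
  reason.

  Let $U$ be a small ball around $p$, and put
  $\ell(x)=\langle\log_px,\nu\rangle$. Fix $\tau>0$ smaller than
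  $d(p,q)$ and than the radius of $U$, and then fix a sufficiently
  small $\eps$. Every minimal geodesic from $p_1$ to $q$ starts in
  $\{\ell<0\}$ and is in $\{\ell>0\}$ after length $\tau$. For $p_2$,
  the signs are reversed. By compactness of the set of minimal
  geodesics, there are compact sets $K_-\subset\{\ell<0\}$ and
  $K_+\subset\{\ell>0\}$, and neighbourhoods $V_1,V_2,V$ of
  $p_1,p_2,q$, with the following property. Every minimal geodesic from
  $V_1$ to $V$ starts in $K_-$ and passes through the interior of
  $K_+$, and every minimal geodesic from $V_2$ to $V$ starts in $K_+$
  and passes through the interior of $K_-$.

  By Proposition~\ref{prop:directions}, some $g=g_s$ with $s\in S_0$
  takes a value $a$ almost everywhere on $K_+$ and a different value
  $b$ almost everywhere on $K_-$. For fixed $x$ and $t$, the map
  $y\mapsto c_{xy}(t)$ is a diffeomorphism onto its image outside the
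  cut locus of $x$, so null sets can be ignored. Applying
  \eqref{eq:single} with $x\in V_1$ gives $g=a$ almost everywhere on
  $V$. Applying it with $x\in V_2$ gives $g=b$ there, a contradiction.
\end{proof}

\begin{theorem}
  \label{thr:manifolds}
  For a connected complete Riemannian manifold $M$ of dimension
  $n\geq2$, the following statements are equivalent.
  \begin{enumerate}
  \item[(i)] $M$ carries a L\'evy field with jumps.
  \item[(ii)] $M$ carries a L\'evy field with any given symmetric
    exponent.
  \item[(iii)] $M$ embeds isometrically in an $L^1$ space or,
    equivalently, in a median space.
  \item[(iv)] $M$ is a round sphere, a Euclidean space, a real
    hyperbolic space of constant curvature, or a simply connected
    surface without conjugate points.
  \end{enumerate}
\end{theorem}
\begin{proof}
  Example~\ref{ex:chentsov} shows that (iii) implies (ii), which in
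  turn implies (i). In each space listed in (iv), the classical Crofton
  formula expresses $d(x,y)$ as the measure of the half-spaces
  containing exactly one of $x$ and $y$, see \cite{Santalo}. For
  surfaces without conjugate points, these are the sides of complete
  geodesics, taken with the Liouville measure; two such geodesics cross
  at most once. So the map $x\mapsto(A\mapsto\1_A(x)-\1_A(o))$ is an
  isometric embedding in $L^1$, and (iv) implies (iii). It remains to
  derive (iv) from (i).

  \textsl{Dimension $n\geq3$.} Let $R$ be the curvature tensor. If
  $\nu$ is normal to a totally geodesic hypersurface, the Codazzi
  equation gives
  \begin{displaymath}
    \langle R(v,w)w,\nu\rangle=0,\quad v,w\perp\nu.
  \end{displaymath}
  By Proposition~\ref{prop:directions} and continuity, this holds for
  all unit vectors $\nu$. We conclude by \'E.~Cartan's classical
  argument. For a unit vector $w$, every non-zero $v\in w^\perp$ is an
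  eigenvector of $v\mapsto R(v,w)w$. So all planes containing $w$ have
  the same curvature $\kappa(w)$, and $\kappa(v)=\kappa(w)$ if
  $v\perp w$. Any two unit vectors at a point are orthogonal to a third
  one, so $\kappa$ depends only on the point. It is constant by Schur's
  lemma.

  Thus, $M$ is a space form. If it is not simply connected, consider
  the Dirichlet polyhedron of a point in the universal cover. A generic
  point of a facet has exactly two nearest points in the orbit of the
  centre, and in the spherical case they are at distance at most a
  quarter of a great circle from it. This produces two points of $M$
  joined by exactly two minimal geodesics, contrary to
  Lemma~\ref{lemma:two-geodesics}.

  \textsl{Dimension $n=2$.} Let $\Sigma_p$ be the set of points joined
  to $p$ by more than one minimal geodesic. It is dense in the cut
  locus of $p$, see \cite{Bishop}. If all $\Sigma_p$ are empty, then
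  all exponential maps are diffeomorphisms, and $M$ is simply connected
  without conjugate points.

  Assume that $q\in\Sigma_p$. The function $d(p,\cdot)$ is locally
  semiconcave outside $p$. Its superdifferential is the convex hull of
  the terminal unit vectors of the minimal geodesics from $p$, so its
  singular set is $\Sigma_p$. We use two facts about semiconcave
  functions in the plane, see \cite[Section~4.1 and Theorem~4.2.2]{CS}.
  First, the superdifferential is two-dimensional at only countably
  many points. Second, a non-constant arc of singular points starts at
  each singular point where the boundary of the superdifferential
  contains a vector that is not a limit of gradients.

  By the first fact and Lemma~\ref{lemma:two-geodesics}, $\Sigma_p$ is
  countable. By the second, the boundary of the superdifferential at
  $q$ consists of unit vectors, so the superdifferential is the unit
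  disc. Hence, all geodesics from $q$ arrive at $p$ after length
  $d(p,q)$. In particular, $M$ is compact and the cut locus of $q$ is
  $\{p\}$. Now any $q'\in M$ has a farthest point $p'$, and the two are
  joined by more than one minimal geodesic. So the same conclusion
  applies to $q'$. A closed surface in which every cut locus is a
  single point is a round sphere by Green's theorem, see \cite{Green}
  and \cite[Chapter~5]{Besse}.
\end{proof}

\begin{remark}[Locality]
  Proposition~\ref{prop:directions} uses the field only on $U$. Thus,
  for $n\geq3$, a connected open subset of $M$ which embeds
  isometrically in $L^1$ has constant curvature.
\end{remark}

\begin{remark}[Stable fields]
  Let $0<\alpha\leq1$, and consider symmetric $\alpha$-stable fields
  whose increments have scale parameter $d(x,y)^H$, as in \cite{Istas}.
  The triangle inequality forces $H\leq1/\alpha$. If $H=1/\alpha$, a
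  spectral representation gives $d(x,y)=\int|f_x-f_y|^\alpha$. Since
  the metric $|s-t|^\alpha$ on $\R$ embeds in $L^1$, so does $M$.
  Hence, such a field with $H=1/\alpha$ exists exactly on the manifolds
  in Theorem~\ref{thr:manifolds}(iv).
\end{remark}

\section{Invariant L\'evy measures and pluriharmonic functions}
\label{sec:stationary}

We now consider measures on two-valued functions which are invariant
under a group. Let $N=M\times M'$, where $M$ is a connected K\"ahler
manifold of complex dimension $k\geq2$ with K\"ahler form $\omega$, and
$M'$ is a connected Riemannian manifold, possibly a point. Let a group
$\Gamma$ act on $M$ by holomorphic isometries and on $M'$ by
isometries. Assume that the diagonal action on $N$ is free, properly
discontinuous and cocompact.

Let $\Gamma$ also act on a $\sigma$-finite measure space $(\sW,\mu)$,
preserving $\mu$. Let $H\mapsto A_H\subset\Gamma$ be a measurable
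equivariant map on $\sW$ such that
\begin{equation}
  \label{eq:finite}
  \mu\{H:\gamma\in A_H,\ \gamma'\notin A_H\}<\infty,
  \quad\gamma,\gamma'\in\Gamma.
\end{equation}
The image of $\mu$ under $H\mapsto\1_{A_H}-\1_{A_H}(e)$ is then the
L\'evy measure of a compound Poisson field on $\Gamma$ with stationary
increments.

Choose a smooth compactly supported $\chi\geq0$ on $N$ whose translates
$\chi_\gamma=\chi\circ\gamma^{-1}$ sum to one, and put
\begin{displaymath}
  f_H=\sum_{\gamma\in A_H}\chi_\gamma.
\end{displaymath}
All differential operators below, and the heat semigroup
$P_t=e^{t\Delta}$, act in the variable $x\in M$. The following result
is a variant of the Bochner argument of Siu \cite{Siu}.

\begin{proposition}
  \label{prop:pluriharmonic}
  For almost all $(H,z)\in\sW\times M'$, every weak$^*$ limit point in
  $L^\infty(M)$ of the sequence $P_{2^j}f_H(\cdot,z)$, $j\geq1$, is
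  pluriharmonic.
\end{proposition}
\begin{proof}
  For a $\Gamma$-invariant function $F$ on $\sW\times N$, write
  \begin{displaymath}
    \sI(F)=\int_{\sW}\int_N\chi F\,d\vol\,d\mu.
  \end{displaymath}
  By invariance, the integral of $|F|$ over $\sW\times K$ is at most
  $C_K\sI(|F|)$ for each compact $K\subset N$.

  Let $V$ be an invariant vector field tangent to $M$ and smooth in
  $x$, with $\sI(|V|+|\dv V|)<\infty$. Integrate by parts, insert
  $\sum\chi_\gamma=1$, and translate each term by $\gamma^{-1}$. This
  gives
  \begin{equation}
    \label{eq:stokes}
    \sI(\dv V)=-\iint\langle\nabla\chi,V\rangle
    =-\iint\chi\Big\langle\nabla\sum_\gamma\chi_\gamma,V\Big\rangle=0.
  \end{equation}
  The same change of variables and the symmetry of the heat kernel show
  that $P_t$ is symmetric for the inner product $\sI(FF')$. By Jensen's
  inequality, it is a contraction.

  Write $f(H,\cdot)=f_H$. Each derivative of $f$ of positive order is
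  bounded. On a compact subset of $N$ it vanishes unless $A_H$ splits a
  fixed finite subset of $\Gamma$. So it is square-integrable with
  respect to $\sI$, by \eqref{eq:finite}. Put $h=\Delta f$, $w=P_tf$
  and
  \begin{displaymath}
    \phi=w-f=\int_0^tP_sh\,ds.
  \end{displaymath}
  Then $\phi$ and $\Delta^j\phi=P_t\Delta^jf-\Delta^jf$, $j\geq1$, are
  square-integrable. By interior elliptic estimates, so are all
  derivatives of $\phi$, and hence all derivatives of $w$ of positive
  order. This justifies the uses of \eqref{eq:stokes} below.

  Since $\Delta\phi=P_th-h$, we have
  \begin{align*}
    0\leq\sI(|\nabla w|^2)
    &=\sI(|\nabla f|^2)-\sI\big(\phi\,(h+P_th)\big)\\
    &=\sI(|\nabla f|^2)-\int_0^{2t}\sI\big((P_{s/2}h)^2\big)\,ds.
  \end{align*}
  The last integrand does not increase in $s$, and $\Delta w=P_th$.
  Therefore,
  \begin{equation}
    \label{eq:decay}
    \sI\big((\Delta w)^2\big)\leq\frac{\sI(|\nabla f|^2)}{2t}.
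  \end{equation}

  Let $a_1,\dots,a_k$ be the eigenvalues of
  $\alpha=i\partial\bar\partial w$ with respect to $\omega$. Then
  \begin{displaymath}
    d\big(i\bar\partial w\wedge\alpha\wedge\omega^{k-2}\big)
    =\alpha\wedge\alpha\wedge\omega^{k-2}
    =\frac{(\sum a_j)^2-\sum a_j^2}{k(k-1)}\,\omega^k.
  \end{displaymath}
  By \eqref{eq:stokes}, $\sI(\sum a_j^2)=\sI((\sum a_j)^2)$. Since
  $\sum a_j$ is a constant multiple of $\Delta w$, \eqref{eq:decay}
  shows that $\sI(|\partial\bar\partial P_{2^j}f|^2)$ is summable in
  $j$. Hence, for almost all $(H,z)$, we have
  $\partial\bar\partial P_{2^j}f_H(\cdot,z)\to0$ in
  $L^2_{\mathrm{loc}}(M)$. Every weak$^*$ limit point $u$ then
  satisfies $\partial\bar\partial u=0$ as a distribution, and so is
  pluriharmonic.
\end{proof}

Now let $M$ be the universal cover of a compact K\"ahler manifold whose
fundamental group is non-elementary hyperbolic. Denote by $\partial M$
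its Gromov boundary and by $(x|y)_o$ the Gromov product. The Laplacian
on $M$ has a spectral gap by \cite{Brooks}, so the Green operator is
bounded on $L^2$. By Harnack's inequality, the Green function
$G(\cdot,o)$ is then square-integrable outside a ball around $o$ and
tends to zero at infinity. We use the following results of Ancona
\cite{Ancona}.
\begin{enumerate}
\item[(A1)] Brownian motion started at $x$ converges almost surely to a
  point of $\partial M$. The distributions $\lambda_x$ of the limit are
  mutually absolutely continuous and have full support.
\item[(A2)] For every $K$, there is $C$ such that
  $(d\lambda_x/d\lambda_o)(\xi)\leq C\,G(x,o)$ whenever
  $(x|\xi)_o\leq K$.
\end{enumerate}
The next proof follows the cup product argument used in \cite{DG,NR}.

\begin{proposition}
  \label{prop:fibration}
  Let $M$ be the universal cover of a compact K\"ahler manifold of
  complex dimension $k\geq2$ with non-elementary hyperbolic fundamental
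  group $\Gamma$. Assume that a pluriharmonic function $u$ satisfies
  $0<u(x)\leq\lambda_x(L)$ for all $x\in M$, where $L$ is a closed
  proper subset of $\partial M$. Then the quotient of $\Gamma$ by a
  finite normal subgroup is a uniform lattice in $\mathrm{PSL}_2(\R)$.
\end{proposition}
\begin{proof}
  Some element of $\Gamma$ of infinite order has both fixed points
  outside $L$. A large power $\gamma$ of it satisfies
  $L\cap\gamma L=\emptyset$. Put $v=u\circ\gamma^{-1}$, so that
  $v(x)\leq\lambda_x(\gamma L)$. The Gromov products between points of
  $L$ and points of $\gamma L$ are bounded. By hyperbolicity, there is
  $K$ such that, for each $x\in M$, the bound $(x|\xi)_o\leq K$ holds
  either for all $\xi\in L$ or for all $\xi\in\gamma L$. By (A2),
  \begin{displaymath}
    uv\leq\min(u,v)\leq\min\big(1,C\,G(\cdot,o)\big).
  \end{displaymath}
  Thus, $uv$ is square-integrable and tends to zero at infinity.

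  The forms $\partial u$ and $\partial v$ are closed and holomorphic.
  Put $\eta=\partial u\wedge\partial v$ and
  $\beta=u\,\partial v\wedge\bar\eta\wedge\omega^{k-2}$. Then
  $d\beta=\eta\wedge\bar\eta\wedge\omega^{k-2}$ is a positive multiple
  of $|\eta|^2\omega^k$. The gradient estimate for positive harmonic
  functions gives $|\nabla u|\leq Cu$ and $|\nabla v|\leq Cv$. Hence,
  $|\beta|+|d\beta|\leq C(uv)^2$ is integrable. Stokes' theorem on the
  complete manifold $M$ yields $\int d\beta=0$, and so $\eta=0$.

  Since $M$ is simply connected, $u$ and $v$ are the real parts of
  holomorphic functions $F_1$ and $F_2$ with $dF_1\wedge dF_2=0$. They
  are not constant, because $uv$ is positive and tends to zero. Near a
  regular point of the reduced hypersurface $\{F_1=a\}$, there are
  coordinates in which $F_1=a+z_1^m$. In these coordinates $F_2$
  depends only on $z_1$. So $F_2$ is constant on each \emph{level} of
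  $F_1$, that is, on each connected component of a fibre. Then $uv$ is
  a positive constant on each level, and all levels are compact.

  By the Stein factorisation theorem for maps with compact levels
  \cite{Cartan}, the levels are the fibres of a proper holomorphic map
  $\pi$ from $M$ onto a Riemann surface $\Sigma$, and holomorphic
  functions descend along $\pi$. Since $M$ is simply connected and the
  fibres are connected, $\Sigma$ is simply connected. It carries the
  bounded non-constant harmonic function induced by $u$, so it is the
  disc.

  A translate of a level is a compact connected analytic set, and so
  $F_1$ is constant on it. Hence, $\Gamma$ permutes the levels and acts
  holomorphically on $\Sigma$. This action is cocompact, and it is
  properly discontinuous because $\pi$ is proper. In particular, its
  kernel is finite.
\end{proof}

\section{Group actions on median spaces}
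\label{sec:median}

An isometric action of $\Gamma$ on a metric space $Y$ is \emph{proper}
if $\{\gamma:d(y,\gamma y)\leq r\}$ is finite for all $y$ and $r$. It
is \emph{cobounded} if the translates of some ball cover $Y$. A
\emph{half-space} of a median space is a convex set with a convex
complement.

We say that a median space has \emph{bounded hulls} if the convex hull
of every ball is bounded. This holds in finite rank, where the hull is
obtained by adding intermediate points a bounded number of times, see
\cite[Lemma~6.4]{Bowditch}. It also holds for locally convex median
spaces with compact closed balls. In that case a ball is covered by
finitely many bounded convex sets, and the hull of the union of two
convex sets consists of the points between them.

\begin{example}[Real hyperbolic spaces]
  \label{ex:CD}
  Consider the measurable ways of choosing one side of each hyperplane
  of $\mathbb H^n$, such that a side containing a chosen side is also
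  chosen. The distance between two choices is the Crofton measure of
  the hyperplanes where they differ. Each $x\in\mathbb H^n$ defines a
  choice $\sigma_x$. The choices at a finite distance from $\sigma_x$,
  taken up to null sets, form a median space $Y_n$. By \cite{CD}, all
  of $Y_n$ is within a bounded distance of $\mathbb H^n$.

  This space has bounded hulls. Indeed, a choice that differs from
  $\sigma_x$ at a hyperplane at distance $t$ from $x$ also differs at
  all hyperplanes separating $x$ from that one. Their measure tends to
  infinity with $t$. So all choices in a given ball around $\sigma_x$
  agree with $\sigma_x$ outside a fixed set of finite measure. The
  choices with this property form a bounded convex set.

  Consequently, a group acting properly and cocompactly on a product of
  real hyperbolic spaces acts properly and coboundedly on a median
  space with bounded hulls, namely the $\ell^1$-product of the
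  corresponding spaces $Y_n$.
\end{example}

In the next two lemmas, $\Gamma$ acts on $N=M\times M'$ as in
Section~\ref{sec:stationary}, and one of the following holds:
\begin{enumerate}
\item[(a)] $M$ is simply connected, $M'$ is a point, and $\Gamma$ is
  non-elementary hyperbolic;
\item[(b)] $M$ is a complex hyperbolic space, and $M'$ is a product of
  real and complex hyperbolic spaces of real dimension at least two,
  possibly with no factors.
\end{enumerate}
In both cases $M$ is Gromov hyperbolic and (A1) holds. We assume that
$\Gamma$ also acts properly and coboundedly on a median space $Y$, and
we fix $y\in Y$ and $o\in N$.

\begin{lemma}
  \label{lemma:coarse}
  The map $\gamma o\mapsto\gamma y$ extends to a quasi-isometry from
  $N$ to $Y$. For every $\rho>0$, there is $R>0$ such that
  \begin{displaymath}
    d\big(\gamma y,\med(\gamma y,\gamma_1y,\gamma_2y)\big)<R
  \end{displaymath}
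  whenever $\gamma o,\gamma_1o,\gamma_2o$ are within distance $\rho$ of
  points $(x,z),(x_1,z),(x_2,z)$, respectively, with $x$ between $x_1$
  and $x_2$ in $M$.
\end{lemma}
\begin{proof}
  The group $\Gamma$ is finitely generated and acts coboundedly. So
  there is $r>0$ such that any $a,b\in Y$ are joined by a chain
  $a=a_0,\dots,a_m=b$ with steps at most $r$. Put $b_0=a$ and
  $b_i=\med(b_{i-1},a_i,b)$. Then $b_m=b$, and $b_i$ lies between
  $b_{i-1}$ and $b$, so the steps of the new chain sum to $d(a,b)$.
  Furthermore, $b_{i-1}=\med(b_{i-1},a_{i-1},b)$. The median is
  $1$-Lipschitz in each argument, so these steps are at most $r$. Thus,
  $Y$ is quasi-geodesic, and the first claim follows from the
  \v{S}varc--Milnor lemma.

  In case (a), concatenating such chains shows that the median of three
  points lies on uniform quasi-geodesics between each two of them. By
  the Morse lemma, its image in $M$ is uniformly close to all three
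  sides of the corresponding geodesic triangle. For the triangle
  $x,x_1,x_2$, this means that it is uniformly close to $x$.

  In case (b), the median of $Y$, transported by the quasi-isometry, is
  a coarse median on $N$ in the sense of \cite{Bowditch}. Another one
  is obtained by taking centres of triangles in each factor. Call a
  geodesic hyperbolic space bushy if every point is uniformly close to
  the centre of an ideal triangle; this holds for all factors of $N$.
  Fioravanti and Sisto \cite{FS} proved that any two coarse medians on
  a finite product of bushy hyperbolic spaces are at a bounded distance
  from each other. The second coarse median sends
  $(x,z),(x_1,z),(x_2,z)$ to a point uniformly close to $(x,z)$, and
  the claim follows.
\end{proof}

\begin{lemma}
  \label{lemma:deep}
  If $Y$ has bounded hulls, then there exist a pluriharmonic function
  $u$ on $M$ and a closed proper subset $L$ of $\partial M$ such that
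  $0<u(x)\leq\lambda_x(L)$ for all $x\in M$.
\end{lemma}
\begin{proof}
  By \cite[Theorem~5.1]{CDH}, there is an isometry-invariant measure on
  the partitions of $Y$ into two half-spaces, such that the partitions
  separating $a$ from $b$ have measure $d(a,b)$. Let $D$ be the
  countable set generated from $\Gamma y$ by taking medians, and let
  $\sW$ be the family of non-empty proper half-spaces of $D$. Restrict
  the partitions to $D$ and count both of their sides. This gives a
  $\sigma$-finite invariant measure $\mu$ on $\sW$ with
  \begin{displaymath}
    \mu\{H:b\in H,\ a\notin H\}=d(a,b),\quad a,b\in D.
  \end{displaymath}
  Put $A_H=\{\gamma:\gamma y\in H\}$, and define $f_H$ as in
  Section~\ref{sec:stationary}. Condition \eqref{eq:finite} holds.

  Let $\chi$ be supported by $B(o,\rho)$, and let geodesic triangles in
  $M$ be $\delta$-slim. Let $R$ be the constant of
  Lemma~\ref{lemma:coarse} for $\rho+1+2\delta$, and let $R_1$ be the
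  diameter of the convex hull of $B(y,R)$. For $a,b\in\Gamma y$, we
  claim that
  \begin{equation}
    \label{eq:shallow}
    \mu\{H:b\in H,\ a\notin H,\ H\cap B(a,R)\neq\emptyset\}\leq R_1.
  \end{equation}
  Enumerate $D\cap B(a,R)$ as $w_1,w_2,\dots$, and put $c_0=a$ and
  $c_i=\med(c_{i-1},w_i,b)$. All $c_i$ belong to the hull of $B(a,R)$.
  A half-space containing $b$ and one of $w_1,\dots,w_m$ contains
  $c_m$. Those among them which miss $a$ have measure at most
  $d(a,c_m)\leq R_1$. Letting $m$ grow proves \eqref{eq:shallow}.

  Fix a geodesic line $c:\R\to M$ and $z_0\in M'$. Choose $\gamma o$
  and $\gamma'o$ within distance $\rho$ of $(c(0),z_0)$ and
  $(c(T),z_0)$, and put $a=\gamma y$ and $b=\gamma'y$. For large $T$,
  we have $d(a,b)>2R_1$. Apply \eqref{eq:shallow} to $H$, and also to
  $D\setminus H$ with $a$ and $b$ interchanged. It follows that the set
  $\sW_0$ of all $H$ with
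  \begin{displaymath}
    H\cap B(a,R)=\emptyset,\qquad (D\setminus H)\cap B(b,R)=\emptyset
  \end{displaymath}
  has positive measure.

  Choose $H\in\sW_0$ and $z\in B(z_0,1)$ for which the conclusion of
  Proposition~\ref{prop:pluriharmonic} holds, and write
  $f=f_H(\cdot,z)$. Let $L$ and $L'$ be the sets of accumulation points
  in $\partial M$ of $\{f>0\}$ and $\{f<1\}$, respectively.

  Suppose that $L$ contains both ends of $c$. Then there are
  $x_1,x_2\in\{f>0\}$ joined by a minimal geodesic which passes within
  $2\delta$ of $c(0)$. Since $f(x_i)>0$, there is $\gamma_i$ with
  $\gamma_iy\in H$ and with $\gamma_io$ within distance $\rho$ of
  $(x_i,z)$. The point $\med(a,\gamma_1y,\gamma_2y)$ belongs to $H$ by
  convexity and to $B(a,R)$ by Lemma~\ref{lemma:coarse}. This
  contradicts $H\in\sW_0$. Thus, $L\neq\partial M$. The same argument
  with $b$ and $D\setminus H$ gives $L'\neq\partial M$.

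  Along a Brownian path whose limit is outside $L$, the function $f$ is
  eventually zero. If the limit is outside $L'$, it is eventually one.
  By (A1) and Fatou's lemma,
  \begin{displaymath}
    0<\lambda_x(\partial M\setminus L')\leq\liminf_{t\to\infty}P_tf(x)
    \leq\limsup_{t\to\infty}P_tf(x)\leq\lambda_x(L).
  \end{displaymath}
  Any weak$^*$ limit point $u$ of $P_{2^j}f$ is pluriharmonic and lies
  between the same two continuous bounds.
\end{proof}

\begin{theorem}
  \label{thr:lattices}
  Let $\Gamma$ be a discrete cocompact group of isometries of a
  symmetric space $N$ of non-compact type. Then $\Gamma$ acts properly
  and coboundedly on a median space with bounded hulls if and only if
  $N$ is a product of real hyperbolic spaces.
\end{theorem}
\begin{proof}
  \textsl{Sufficiency} is Example~\ref{ex:CD}.

  \textsl{Necessity.} By Selberg's lemma, we may pass to a subgroup of
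  finite index and assume that $\Gamma$ is torsion-free and lies in the
  identity component of the isometry group of $N$. A group acting
  properly on a median space has the Haagerup property, see \cite{CDH}.
  This property passes from a lattice to the ambient Lie group, and it
  forces every irreducible factor of $N$ to be a real or complex
  hyperbolic space, see \cite[Proposition~6.1.5 and
  Theorem~4.0.1]{CCJJV}.

  Suppose that one of the factors is the complex hyperbolic space $M$
  of complex dimension $k\geq2$. Then we are in case (b). Let $u$ and
  $L$ be given by Lemma~\ref{lemma:deep}, and realise $M$ as the unit
  ball of $\mathbb C^k$. The explicit Poisson kernel shows that
  $\lambda_x(L)$, and hence $u(x)$, tends to zero as $x$ approaches any
  point of the sphere outside $L$. Since $k\geq2$, some complex line
  meets the ball in a small disc whose boundary circle misses $L$. On
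  this disc, $u$ is harmonic and positive with zero boundary values,
  which is impossible.
\end{proof}

In particular, a uniform lattice in $\mathrm{PU}(k,1)$, $k\geq2$, has
no proper cobounded action on a median space of finite rank, and no
proper cocompact action on a locally convex median space with compact
closed balls. Recall that a \emph{K\"ahler group} is the fundamental
group of a compact K\"ahler manifold.

\begin{theorem}
  \label{thr:kaehler}
  An infinite hyperbolic K\"ahler group acts properly and coboundedly
  on a median space with bounded hulls if and only if its quotient by a
  finite normal subgroup is a uniform lattice in $\mathrm{PSL}_2(\R)$.
\end{theorem}
\begin{proof}
  \textsl{Sufficiency} is Example~\ref{ex:CD} for $\mathbb H^2$.

  \textsl{Necessity.} The group is not virtually cyclic, since its
  subgroups of finite index are K\"ahler and so have even first Betti
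  number. If the manifold has complex dimension one, the claim follows
  from uniformisation. Otherwise, its universal cover falls under case
  (a), and we apply Lemma~\ref{lemma:deep} and
  Proposition~\ref{prop:fibration}.
\end{proof}

\begin{remark}[Unbounded hulls]
  In the proofs of necessity, boundedness of hulls enters only through
  \eqref{eq:shallow}. It provides half-spaces both of whose sides avoid
  a large ball. We do not know whether a uniform lattice in
  $\mathrm{PU}(k,1)$, $k\geq2$, can act properly and coboundedly on a
  median space in which some ball has an unbounded convex hull.
\end{remark}

\begin{thebibliography}{99}
\small

\bibitem{Ancona} A.~Ancona. Th\'eorie du potentiel sur les graphes et
  les vari\'et\'es. In \emph{\'Ecole d'\'et\'e de Probabilit\'es de
  Saint-Flour XVIII}, Lecture Notes in Math. 1427, Springer, 1990,
  1--112.

\bibitem{Besse} A.~L. Besse. \emph{Manifolds all of whose Geodesics are
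  Closed}. Springer, 1978.

\bibitem{Bishop} R.~L. Bishop. Decomposition of cut loci. \emph{Proc.
  Amer. Math. Soc.} 65 (1977), 133--136.

\bibitem{Bowditch} B.~H. Bowditch. Coarse median spaces and groups.
  \emph{Pacific J. Math.} 261 (2013), 53--93.

\bibitem{Brooks} R.~Brooks. The fundamental group and the spectrum of
  the Laplacian. \emph{Comment. Math. Helv.} 56 (1981), 581--598.

\bibitem{CS} P.~Cannarsa and C.~Sinestrari. \emph{Semiconcave
  Functions, Hamilton--Jacobi Equations, and Optimal Control}.
  Birkh\"auser, 2004.

\bibitem{Cartan} H.~Cartan. Quotients of complex analytic spaces. In
  \emph{Contributions to Function Theory}, Tata Institute, Bombay,
  1960, 1--15.

\bibitem{CD} I.~Chatterji and C.~Dru\c{t}u. Median geometry for spaces
  with measured walls and for groups. arXiv:1708.00254.

\bibitem{CDH} I.~Chatterji, C.~Dru\c{t}u and F.~Haglund. Kazhdan and
  Haagerup properties from the median viewpoint. \emph{Adv. Math.} 225
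  (2010), 882--921.

\bibitem{CK} J.~Cheeger and B.~Kleiner. Metric differentiation,
  monotonicity and maps to $L^1$. \emph{Invent. Math.} 182 (2010),
  335--370.

\bibitem{Chentsov} N.~N. Chentsov. L\'evy Brownian motion for several
  parameters and generalized white noise. \emph{Theory Probab. Appl.} 2
  (1957), 265--266.

\bibitem{CCJJV} P.-A. Cherix, M.~Cowling, P.~Jolissaint, P.~Julg and
  A.~Valette. \emph{Groups with the Haagerup Property}. Birkh\"auser,
  2001.

\bibitem{DG} T.~Delzant and M.~Gromov. Cuts in K\"ahler groups. In
  \emph{Infinite Groups: Geometric, Combinatorial and Dynamical
  Aspects}, Birkh\"auser, 2005, 31--55.

\bibitem{DP} T.~Delzant and P.~Py. Cubulable K\"ahler groups.
  \emph{Geom. Topol.} 23 (2019), 2125--2164.

\bibitem{FH} J.~Faraut and K.~Harzallah. Distances hilbertiennes
  invariantes sur un espace homog\`ene. \emph{Ann. Inst. Fourier} 24
  (1974), 171--217.

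\bibitem{Fioravanti} E.~Fioravanti. Superrigidity of actions on finite
  rank median spaces. \emph{Adv. Math.} 352 (2019), 1206--1252.

\bibitem{FS} E.~Fioravanti and A.~Sisto. On uniqueness of coarse median
  structures. arXiv preprint, 2025.

\bibitem{Green} L.~W. Green. Auf Wiedersehensfl\"achen. \emph{Ann. of
  Math.} 78 (1963), 289--299.

\bibitem{IMV} A.~Ilienko, I.~Molchanov and T.~Vison\`a. Random
  valuations. arXiv:2608.19976.

\bibitem{Istas} J.~Istas. Manifold indexed fractional fields.
  \emph{ESAIM Probab. Stat.} 16 (2012), 222--276.

\bibitem{Kokkendorff} S.~L. Kokkendorff. Does negative type
  characterize the round sphere? \emph{Proc. Amer. Math. Soc.} 135
  (2007), 3695--3702.

\bibitem{Mori} T.~Mori. Representation of linearly additive random
  fields. \emph{Probab. Theory Related Fields} 92 (1992), 91--115.

\bibitem{MC} E.~A. Morozova and N.~N. Chentsov. P.~L\'evy's random
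  fields. \emph{Theory Probab. Appl.} 13 (1968), 153--156.

\bibitem{NR} T.~Napier and M.~Ramachandran. Structure theorems for
  complete K\"ahler manifolds and applications to bimeromorphic
  geometry. \emph{Geom. Funct. Anal.} 5 (1995), 809--851.

\bibitem{Robertson} G.~Robertson. Crofton formulae and geodesic
  distance in hyperbolic spaces. \emph{J. Lie Theory} 8 (1998),
  163--172.

\bibitem{Rosinski} J.~Rosi\'nski. Representations and isomorphism
  identities for infinitely divisible processes. \emph{Ann. Probab.} 46
  (2018), 3229--3274.

\bibitem{Santalo} L.~A. Santal\'o. \emph{Integral Geometry and
  Geometric Probability}. Addison-Wesley, 1976.

\bibitem{Sato} K.~Sato. \emph{L\'evy Processes and Infinitely Divisible
  Distributions}. Cambridge University Press, 1999.

\bibitem{Siu} Y.-T. Siu. The complex-analyticity of harmonic maps and
  the strong rigidity of compact K\"ahler manifolds. \emph{Ann. of
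  Math.} 112 (1980), 73--111.

\bibitem{TKU} S.~Takenaka, I.~Kubo and H.~Urakawa. Brownian motion
  parametrized with metric space of constant curvature. \emph{Nagoya
  Math. J.} 82 (1981), 131--140.

\bibitem{Venet} N.~Venet. On the existence of fractional Brownian
  fields indexed by manifolds with closed geodesics. arXiv:1612.05984.

\end{thebibliography}

\end{document}
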